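\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ud}{\mathbb D}
\newcommand{\sq}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Var}{Var}

\title{Almost sure Minkowski content and Gaussian fluctuations\\
for the Liouville quantum gravity metric}
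\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N_\ep(A)$ be the number of $\ep$-balls of the $\gamma$-Liouville quantum gravity (LQG) metric needed to cover $A$, where $\gamma\in(0,2)$. We prove that, almost surely, $\ep^{d_\gamma}N_\ep(A)$ converges to a constant times the LQG area of $\overline A$ for all bounded sets $A$ at once. This strengthens a theorem of Gwynne and Sung. We bound the remainder, uniformly in $A$, with the optimal exponent. We also prove a central limit theorem: the remainder, multiplied by $\ep^{d_\gamma/2}$, converges to a nondegenerate white noise whose intensity is proportional to the LQG measure.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Fix $\gamma\in(0,2)$ and let $h$ be a variant of the Gaussian free field (GFF) on $\C$. Liouville quantum gravity (LQG) attaches two objects to $h$. One is the area measure $\mu_h$, a regularization of $e^{\gamma h}\,d^2z$ \cite{Kah,DS}. The other is the metric $D_h$ constructed in \cite{DDDF,GM}. This metric induces the Euclidean topology, but its Hausdorff and Minkowski dimensions are equal to a constant $d=d_\gamma>2$ \cite{GP,AFS}.

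Gwynne and Miller \cite[Problem 7.10]{GM} asked whether $\mu_h$ can be read off from $D_h$. For the Brownian sphere, which corresponds to $\gamma=\sqrt{8/3}$, Le Gall \cite{LG} identified the volume as a Hausdorff measure. Gwynne and Sung \cite{GS} answered the question for every $\gamma$. Write $N_\ep(A)=N_\ep(A;D_h)$ for the least number of open $D_h$-balls of radius $\ep$ that cover $A$. They proved that
\begin{equation}\label{eq:GS}
\mathfrak b_\ep^{-1}N_\ep(A)\longrightarrow\mu_h(A)\quad\text{in probability}
\end{equation}
for each deterministic bounded Borel set, or random compact set, with $\mu_h(\bd A)=0$. Here $\mathfrak b_\ep$ is the expected covering number of a space-filling SLE segment of unit area, which they showed to be regularly varying and comparable to $\ep^{-d}$. They left open almost sure convergence and the rate of convergence. We know of no later improvement of \eqref{eq:GS}.

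In this paper we prove almost sure convergence with a pure power normalization and no condition on $\bd A$. We then determine the size and the limiting law of the error.

Related results are known for other models. Miller and Yuan \cite{MY} recently proved almost sure convergence, with a pure power, for covering numbers of CLE gaskets. Berestycki and Wong \cite{BW} proved a Weyl law in probability for LQG. For eigenvalue counts of random recursive fractals, Charmoy, Croydon and Hambly \cite{CCH} obtained central limit theorems by renewal theory. White noise with a multiplicative chaos intensity also arises as a limit of complex chaos; see Lacoin \cite{Lac}.

\subsection{Main results}

\begin{thm}\label{thm:as}
For each $\gamma\in(0,2)$ there is a constant $\mathsf c\in(0,\infty)$ with the following property. If $h$ is a whole-plane GFF plus a continuous function, then almost surely
\begin{equation}\label{eq:as}
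\lim_{\ep\to0}\ep^{d}N_\ep(A;D_h)=\mathsf c\,\mu_h(\overline A)\qquad\text{for every bounded }A\subset\C .
\end{equation}
Moreover, $\mathfrak b_\ep=\mathsf c\,\ep^{-d}+O(\ep^{-d/2-\delta})$ for every $\delta>0$.
\end{thm}

The remainder is controlled by the covering numbers of the boundary. Set
\begin{equation}\label{eq:E}
\cE_\ep(A):=\sup\Big\{(s/\ep)^{d/2}N_s(\bd A):\ \ep\le s\le\ep\vee\mu_h(\overline A)^{1/d}\Big\}.
\end{equation}

\begin{thm}\label{thm:rate}
Let $h$ be a whole-plane GFF. Almost surely, for all $\delta,R>0$ there is $C<\infty$ such that
\[
\big|N_\ep(A)-\mathsf c\,\ep^{-d}\mu_h(\overline A)\big|\le C\ep^{-\delta}\cE_\ep(A)
\qquad\text{for all }A\subset B_R(0)\text{ and }\ep\in(0,1).
\]
In particular, if $\bd A$ has upper Minkowski dimension $d'$ with respect to $D_h$, then the left side is $O(\ep^{-\max(d/2,\,d')-\delta})$.
\end{thm}

Given $h$, let $\mathcal W$ be a white noise with intensity $\mu_h$. Thus $\mathcal W$ is conditionally a centered Gaussian process, and $\mathcal W(A)$ and $\mathcal W(A')$ have conditional covariance $\mu_h(A\cap A')$.

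\begin{thm}\label{thm:clt}
For each $\gamma\in(0,2)$ there is a constant $\sigma\in(0,\infty)$ with the following property. Let $h$ be a whole-plane GFF with mean zero on the unit circle. Let $A_1,\dots,A_m$ be deterministic compact sets whose boundaries have Euclidean upper Minkowski dimension less than $1+\gamma^2/8$. Then, as $\ep\to0$,
\[
\Big(\ep^{d/2}\big(N_\ep(A_i)-\mathsf c\,\ep^{-d}\mu_h(A_i)\big)\Big)_{i\le m}
\longrightarrow\big(\sigma\mathcal W(A_i)\big)_{i\le m}
\]
in law, jointly with any random variable determined by $h$.
\end{thm}

The exponents in these theorems cannot be improved. Since $\sigma>0$, the exponent $d/2$ in Theorem~\ref{thm:rate} is attained when $A$ is a square. If $d'>d/2$, then the exponent $d'$ is attained by any compact set of zero area and dimension $d'$. Finally, by the KPZ formula \cite{GP}, a deterministic compact Lebesgue-null set of Hausdorff dimension greater than $1+\gamma^2/8$ has $D_h$-dimension greater than $d/2$. Theorem~\ref{thm:clt} fails for every such set.

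We do not compute $\mathsf c$ or $\sigma$. Theorem~\ref{thm:clt}, unlike the first two theorems, does not cover sets that depend on $h$. It also leaves out boundaries of dimension exactly $1+\gamma^2/8$.

\subsection{Notations}

\begin{itemize}
\item We put $Q=2/\gamma+\gamma/2$, $\xi=\gamma/d$, and $\langle x\rangle=\max(x,1/x)$.
\item We put $\zeta(s)=\gamma Qs-\gamma^2s^2/2$. Then $\zeta(1/2)=1+\gamma^2/8$, $\zeta(1)=2$, $\zeta'(1)>0$, and $\zeta>2$ on $(1,4/\gamma^2)$.
\item $B_r(z)$ is a Euclidean ball and $\ud=B_1(0)$. The open LQG ball is $\cB_r(z)$, and $\cB_r(A)=\bigcup_{z\in A}\cB_r(z)$. We drop the field from $D_h$ and $\mu_h$ when it is clear. The internal metric of an open set $U$ is $D^U$.
\item Constants $C$ may change from line to line, and may depend on $\gamma$ and on fixed parameters such as $p$ and $\delta$.
\end{itemize}

\subsection{Outline}

Section~\ref{sec:prelim} lists the results that we use and describes the method. Section~\ref{sec:sle} treats space-filling SLE segments. Theorems~\ref{thm:as} and~\ref{thm:rate} are proved in Section~\ref{sec:general}, and Theorem~\ref{thm:clt} in Section~\ref{sec:clt}.

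\section{Preliminaries}\label{sec:prelim}

\subsection{Covering numbers}

To handle sets whose boundary has positive area, we allow a cover to miss part of the set at a price. For $\ell\in(0,\infty)$ and a bounded Borel set $A$, let
\[
N_{\ep,\ell}(A):=\inf\Big\{k+\ell\,\ep^{-d}\mu\Big(A\setminus\bigcup_{i\le k}\cB_\ep(z_i)\Big):\ k\ge0,\ z_1,\dots,z_k\in\C\Big\},
\]
and let $N_{\ep,\infty}:=N_\ep$. Following an idea of \cite[Section 4.1]{GS}, define the \emph{core} $A^\ep:=\{z:\cB_{2\ep}(z)\subset A\}$ and put $N^\circ_{\ep,\ell}(A):=N_{\ep,\ell}(A^\ep)$. We omit $\ell$ when it is infinite.

Both counts are nondecreasing in $A$ and $\ell$ and nonincreasing in $\ep$. They are unchanged when $(D,\mu,\ep)$ is replaced by $(aD,a^d\mu,a\ep)$. The count $N_{\ep,\ell}$ is subadditive.

An $\ep$-ball that meets $A^\ep$ lies in $\inte A$. Hence $N^\circ_{\ep,\ell}(A)$ is determined by the internal metric and the measure on $\inte A$, and
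\begin{equation}\label{eq:super}
\sum_iN^\circ_{\ep,\ell}(A_i)\le N^\circ_{\ep,\ell}(A)\quad\text{if the sets $A_i\subset A$ have disjoint interiors.}
\end{equation}
Since balls are connected, $A\setminus A^\ep\subset\cB_{2\ep}(\bd A)$. Therefore
\begin{equation}\label{eq:layer}
0\le N_{\ep,\ell}(A)-N^\circ_{\ep,\ell}(A)\le N_\ep(\cB_{2\ep}(\bd A)).
\end{equation}

\subsection{Whole-plane GFF and LQG}

We normalize the whole-plane GFF $h$ to have covariance $-\log|x-y|+\log_+|x|+\log_+|y|$, and write $h_r(z)$ for its average on $\bd B_r(z)$. For a bounded open set $U$ disjoint from $\bd\ud$, let $\cO_U=\sigma(h|_{\C\setminus U})$. By the Markov property, $h|_U$ is the sum of an $\cO_U$-measurable harmonic function and a zero-boundary GFF independent of $\cO_U$.

We use the following standard facts.
\begin{itemize}
\item $D_h$ is a length metric, and $D_h^U$ and $\mu_h|_U$ are determined by $h|_U$. Almost surely, $D_{h+f}=e^{\xi f}\cdot D_h$ (Weyl scaling) and $\mu_{h+f}=e^{\gamma f}\mu_h$ for all continuous $f$. Both objects obey the LQG coordinate change rule for a fixed translation and scaling \cite{GM,DS}.
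\item The measure $\mu_h$ has full support. Its mean is Lebesgue measure on $\ud$, and has a locally bounded density on $\C$. The mass of a compact set has finite moments of all positive orders less than $4/\gamma^2$ \cite{RV}.
\item If $K\subset U$ is compact and connected, then $\diam(K;D_h^U)^d$ has finite moments of all positive orders less than $4/\gamma^2$ \cite[Proposition 3.9]{DFGPS}.
\end{itemize}

Let $\sq=(-\frac12,\frac12)^2$. For a square $S=z+r\sq$, define
\[
h^S:=h(z+r\,\cdot)-h_r(z),\qquad M_S:=r^{\gamma Q}e^{\gamma h_r(z)},\qquad W_S:=\diam\big(\overline S;D_h^{B_r(z)}\big).
\]
Then $h^S$ has the law of $h$, and the map $x\mapsto z+rx$ carries $(M_S^{1/d}D_{h^S},M_S\mu_{h^S})$ to $(D_h,\mu_h)$. If $S\subset\sq$, then $B_r(z)\subset\ud$, and the covariance formula gives
\begin{equation}\label{eq:exact}
M_S\text{ is independent of }h^S|_\ud,\qquad h_r(z)\sim N(0,\log(1/r)),\qquad\E M_S^s=r^{\zeta(s)}.
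\end{equation}
For squares with $r\le1$ in any fixed bounded region, we have $\Var h_r(z)=\log(1/r)+O(1)$, and so $\E M_S^s\asymp r^{\zeta(s)}$.

\subsection{Mating-of-trees theory}

Let $h^\gamma$ be the field of a $\gamma$-quantum cone in the circle average embedding. On $\ud$ it has the law of $h-\gamma\log|\cdot|$. Let $\eta$ be an independent whole-plane space-filling SLE$_{16/\gamma^2}$, parameterized so that $\eta(0)=0$ and $\eta$ pushes Lebesgue measure to $\mu=\mu_{h^\gamma}$. We call $\eta(I)$ the \emph{cell} of the interval $I$. It has mass $|I|$, and cells of non-overlapping intervals have disjoint interiors. If an open set lies in $\eta[-T,T]$, then $\eta$ visits it only during $[-T,T]$. The coefficient in \eqref{eq:GS} is $\mathfrak b_\ep=\E N_\ep(\eta[0,1])$.

We need the following results. They rest on \cite{DMS,AFS}, and we number them as in the arXiv version of \cite{GS}.
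\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} As a curve-decorated metric measure space, $(\C,D,\mu,\eta)$ has the same law as $(\C,D,\mu,\eta(\cdot+s))$ for $s\in\R$, and as $(\C,s^{-1/d}D,s^{-1}\mu,\eta(s\,\cdot))$ for $s>0$ \cite[Proposition 2.20]{GS}.
\item\label{M2} The interiors of $\eta(-\infty,0]$ and $\eta[0,\infty)$, each with its internal metric, measure and curve, are independent \cite[Proposition 2.23]{GS}. Together with \ref{M1}, this makes the variables $N^\circ_{\ep,\ell}(\eta(I))$ independent for non-overlapping intervals $I$, as in \cite[Proposition 4.9]{GS}.
\item\label{M3} There is a correlated planar Brownian motion $(L,R)$ with the following property. Every point of $\bd\eta[0,T]$ equals $\eta(s)$ for some $s\in[0,T]$ at which $L$ or $R$ attains its minimum over $[0,s]$ or over $[s,T]$. See \cite[Theorem 1.9]{DMS} and the proof of \cite[Lemma 4.7]{GS}.
\item\label{M4} The variables $N_1(\eta[0,1])$ and $\diam\eta[0,1]$ have finite moments of all positive orders \cite[Lemma 3.10 and Proposition 3.12]{GS}.
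\item\label{M5} For each $k\ge1$ and all $s\in(0,1)$, we have $\E[\mu(\ud\cap\cB_s(0))^k]\le C_ks^{kd-1/2}$ and $\Prob\{\cB_s(0)\not\subset\ud\}\le C_ks^k$ \cite[Lemmas 3.11 and 3.4]{GS}.
\end{enumerate}

\subsection{Proof strategy}

As in \cite{GS}, we begin with cells. Their covering numbers are trapped between a subadditive and a superadditive process, a situation familiar from Euclidean optimization problems \cite{Yuk}. The gap between the two has the order of the square root of the area. A Whitney decomposition into cells then gives Theorem~\ref{thm:rate}, much as in the remainder estimates for fractal drums \cite{Lap}. The penalized counts give Theorem~\ref{thm:as}.

Cells are of no direct use for the central limit theorem, because their boundary effects are as large as the fluctuations. We cut along straight lines instead. Lines have LQG dimension less than $d/2$, because $\zeta(1/2)>1$. Given the field on a grid, the squares of the grid are independent. The main task is to show that the conditional means of their errors are negligible and that the conditional variances are proportional to area. We do this with a renewal equation and a Gaussian mixing estimate.

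\section{Covering numbers of space-filling SLE segments}\label{sec:sle}

Throughout this section the field is $h^\gamma$.

\subsection{Boundary layers}

Let $H=\cB_8(\eta[0,1])$ and $Y=N_1(H)$, and let $J$ be the number of integers $j$ such that $\eta[j,j+1]$ meets $H$. Let $\Theta$ be the least $T\ge1$ such that $B_{1/2}(0)\subset\eta[-T,T]$.

\begin{lem}\label{lem:geom}
The variables $J$ and $Y$ have finite moments of all positive orders, and $\Theta$ has a finite moment of some positive order. For all $p\ge1$ and $\delta>0$,
\begin{equation}\label{eq:bdry}
\big\|N_1(\cB_2(\bd\eta[0,T]))\big\|_p\le CT^{1/2+\delta},\qquad T\ge1.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: cells on the boundary.} Let $\nu_T$ be the number of intervals $[j,j+1]$ that contain a time as in \ref{M3}. Suppose that a Brownian motion attains a running minimum in each of the intervals with indices $0\le j_1<\dots<j_p$, and put $j_0=-1$. Then the motion restarted at time $j_{i-1}+1$ attains a running minimum in $[j_i,j_i+1]$, for each $i$. These events are independent, and by the arcsine law the $i$th has probability at most $C(j_i-j_{i-1})^{-1/2}$. Summing over the indices, for $L$, $R$ and their time reversals, gives $\|\nu_T\|_p\le C\sqrt T$.

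Let $\Phi$ be either $\mu$ or $N_1$. By \ref{M3},
\[
\Phi(\cB_2(\bd\eta[0,T]))\le\nu_T\max_{0\le j\le T}\Phi(\cB_8(\eta[j,j+1])).
\]
If $\Phi(H)$ has all moments, then by \ref{M1} the maximum is $O(T^\delta)$ in every $L^p$. In that case
\begin{equation}\label{eq:Phi}
\|\Phi(\cB_2(\bd\eta[0,T]))\|_p\le CT^{1/2+\delta}.
\end{equation}

\emph{Step 2: the time needed to cover a ball.} By \ref{M1} and \ref{M5}, for all $k\geq 1$ and $x>1$,
\[
\Prob\{\mu(\cB_1(0))>x\}=\Prob\{\mu(\cB_{1/x}(0))>x^{1-d}\}\le C_kx^{1/2-k}.
\]
By scaling and \ref{M4}, the event
\begin{equation}\label{eq:good}
H\subset\cB_x(0),\qquad\mu(\cB_{2x}(0))\le x^{d+1}
\end{equation}
therefore fails with probability smaller than any power of $1/x$. So $\mu(H)$ has all moments, and \eqref{eq:Phi} holds for $\Phi=\mu$.

If $s\in[0,T]$ and $\cB_1(\eta(s))\not\subset\eta[s-T,s+T]$, then $\eta(s)\in\cB_1(\bd\eta[0,T])$. Integrating over $s$ and using \ref{M1} gives $T\,\Prob\{\cB_1(0)\not\subset\eta[-T,T]\}\le CT^{2/3}$. By scaling,
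\begin{equation}\label{eq:cover}
\Prob\{\cB_x(0)\not\subset\eta[-T,T]\}\le C(x^d/T)^{1/3}.
\end{equation}

\emph{Step 3: moments of $J$ and $Y$.} Fix $p$ and let $T=x^{d+3p}$. Outside an event of probability $O(x^{-p})$, the following all hold: \eqref{eq:good}; the inclusion $\cB_x(0)\subset\eta[-T,T]$; and the bounds $\diam\eta[j,j+1]<x$ and $N_1(\eta[j,j+1])\le x$ for $|j|\le T+1$. Every unit cell that meets $H$ then lies in $\cB_{2x}(0)$. Hence $J\le x^{d+1}$ and $Y\le x^{d+2}$. Since $p$ is arbitrary, $J$ and $Y$ have all moments. Now \eqref{eq:Phi} with $\Phi=N_1$ is \eqref{eq:bdry}.

\emph{Step 4: the tail of $\Theta$.} By Weyl scaling and \eqref{eq:exact}, for small $q>0$ the $D$-diameter of $\{2^{-j-1}\le|z|\le2^{-j}\}$, $j\ge1$, has $q$th moment at most $C2^{-j(q\xi(Q-\gamma)-q^2\xi^2/2)}$. As $Q>\gamma$, this is summable for small $q$. Thus $\sup_{B_{1/2}(0)}D(0,\cdot)$ has a finite positive moment, and by \eqref{eq:cover} so does $\Theta$.
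\end{proof}

\subsection{Concentration}

\begin{prop}\label{prop:cell}
For each $\ell\in(0,\infty]$ there is $c_\ell<\infty$ such that, for every $\delta>0$ and every compact interval $I$ of positive length, the variable
\[
X_{I,\ell}:=\sup_{\ep^d\le|I|}\ \frac{\big|N_{\ep,\ell}(\eta(I))-c_\ell|I|\ep^{-d}\big|+\big|N^\circ_{\ep,\ell}(\eta(I))-c_\ell|I|\ep^{-d}\big|}{(|I|\ep^{-d})^{1/2+\delta}}
\]
has finite moments of all positive orders. Its law does not depend on $I$. Moreover, $\mathsf c:=c_\infty>0$ and $c_\ell\to\mathsf c$ as $\ell\to\infty$.
\end{prop}

\begin{proof}
Write $U(T)=N_{1,\ell}(\eta[0,T])$ and $U^\circ(T)=N^\circ_{1,\ell}(\eta[0,T])$. By \ref{M1} and \eqref{eq:super}, $\E U$ is subadditive and $\E U^\circ$ is superadditive. By \eqref{eq:layer} and \eqref{eq:bdry}, $\|U(T)-U^\circ(T)\|_p\le CT^{1/2+\delta}$. Fekete's lemma therefore gives a constant $c_\ell$ with
\begin{equation}\label{eq:fekete}
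\E U^\circ(T)\le c_\ell T\le\E U(T)\le\E U^\circ(T)+CT^{1/2+\delta},\qquad T\ge1.
\end{equation}
With $\ell=\infty$ and $T=\ep^{-d}$, this is the expansion of $\mathfrak b_\ep$ in Theorem~\ref{thm:as}. We have $\mathsf c>0$ because $\mathfrak b_\ep\asymp\ep^{-d}$ \cite[Proposition 1.3]{GS}.

Fix $p\ge2$ and let $a(T)=\|U^\circ(T)-\E U^\circ(T)\|_p$. For $T\ge m$, split $[0,T]$ into $m$ equal intervals $I_i$. Then $U^\circ(T)$ lies between $\sum_iN^\circ_{1,\ell}(\eta(I_i))$ and $\sum_iN_{1,\ell}(\eta(I_i))$. The terms of the first sum are i.i.d.\ by \ref{M2}. The Marcinkiewicz--Zygmund inequality gives
\[
a(T)\le C_p\sqrt m\;a(T/m)+CmT^{1/2+\delta},
\]
with $C_p$ independent of $m$. Fix $m$ so large that $C_p\le m^\delta/2$. Since $a$ is bounded on $[1,m]$ by \ref{M4}, induction gives $a(T)\le CT^{1/2+\delta}$. Thus $U(T)-c_\ell T$ and $U^\circ(T)-c_\ell T$ are $O(T^{1/2+\delta})$ in every $L^p$, for every $\delta>0$.

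By \ref{M1}, the counts of $\eta(I)$ at radius $\ep$ have the laws of $U(T)$ and $U^\circ(T)$ with $T=|I|\ep^{-d}$. Apply the last bound with $\delta/2$ and $p>2/\delta$, and sum over integers $T$. This controls the supremum over those $\ep$ for which $T$ is an integer. Monotonicity in $\ep$ handles the other values.

It remains to show that $c_\ell\to\mathsf c$. Clearly $c_\ell\le\mathsf c$. Fix $\theta>0$ and let $A=\eta[0,T]$. Given fewer than $N^\circ_{1+\theta}(A)$ centers, some point $z\in A^{1+\theta}$ is at distance at least $1+\theta$ from all of them. The ball $\cB_\theta(z)$ then lies in $A^1$ and misses the unit balls about these centers. Its mass is at least $\inf_{w\in A}\mu(\cB_\theta(w))$, which is positive by compactness. So $N^\circ_{1,\ell}(A)\ge N^\circ_{1+\theta}(A)$ for all large $\ell$. By \eqref{eq:fekete} and monotone convergence,
\[
\lim_{\ell\to\infty}c_\ell\ge T^{-1}\E N^\circ_{1+\theta}(\eta[0,T]).
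\]
The right side tends to $\mathsf c(1+\theta)^{-d}$ as $T\to\infty$. Now let $\theta\to0$.
\end{proof}

\section{Generalization to other sets and fields}\label{sec:general}

\subsection{General sets on the quantum cone}

\begin{prop}\label{prop:unif}
Let the field be $h^\gamma$. For all $\delta>0$ and $p\ge1$ there is $\Xi\in L^p$ such that, almost surely, the following hold for all $\ep>0$ and all $A$ with $\overline A\subset B_{1/2}(0)$.
\begin{enumerate}[(i)]
\item Any two of the four numbers
\[
N_\ep(A),\qquad N^\circ_\ep(A),\qquad\mathsf c\,\ep^{-d}\mu(\overline A),\qquad\mathsf c\,\ep^{-d}\mu(\inte A)
\]
differ by at most $\Xi\langle\ep\rangle^\delta\cE_\ep(A)$.
\item $N_\ep(\cB_{2\ep}(A))\le\Xi\langle\ep\rangle^\delta N_\ep(A)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I$ be a dyadic interval of length $s^d$. Put $Y_I=N_s(\cB_{8s}(\eta(I)))$, and let $J_I$ be the number of dyadic intervals of that length whose cells meet $\cB_{8s}(\eta(I))$. By \ref{M1}, these have the laws of $Y$ and $J$. Let $\delta'>0$ be small, and let $X_I=X_{I,\infty}$ be defined with exponent $\delta'$. Put $w(I)=\max(\langle|I|\rangle,\max_{u\in I}|u|)$. There are $O(x^2)$ dyadic intervals with $w(I)\le x$. Hence
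\[
\Xi_0:=\sup_Iw(I)^{-\delta'}(1+X_I+J_I+Y_I)
\]
has all moments.

Choose a dyadic length $u\in[\ep^d,2\ep^d)$. Let $\mathcal I$ be the set of maximal dyadic intervals of length at least $u$ whose cells lie in $\inte A$. Let $\mathcal J$ be the set of dyadic intervals of length $u$ whose cells meet $\bd A$. Since cells are connected, the cells of $\mathcal I\cup\mathcal J$ cover $\overline A$. By \eqref{eq:super},
\begin{gather*}
\sum_{I\in\mathcal I}N^\circ_\ep(\eta(I))\le N^\circ_\ep(A)\le N_\ep(A)\le\sum_{I\in\mathcal I\cup\mathcal J}N_\ep(\eta(I)),\\
\sum_{I\in\mathcal I}|I|\le\mu(\inte A)\le\mu(\overline A)\le\sum_{I\in\mathcal I\cup\mathcal J}|I|.
\end{gather*}
Any two of the four numbers in (i) therefore differ by at most
\begin{equation}\label{eq:whit}
C\sum_{I\in\mathcal I\cup\mathcal J}(1+X_I)(|I|\ep^{-d})^{1/2+\delta'}.
\end{equation}

Every interval in this proof meets $[-\Theta,\Theta]$ and has length between $\ep^d/2$ and $4(\ep^d\vee\Theta)$. So it satisfies $w(I)\le\Lambda:=10\,\Theta\langle\ep\rangle^d$.

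If $I\in\mathcal I$ has length $s^d$, then $\ep\le s\le\mu(\overline A)^{1/d}$, and the cell of the parent of $I$ meets $\bd A$. An $s$-ball meets at most $\Xi_0\Lambda^{\delta'}$ such parent cells, by the definition of $J_I$. So $\mathcal I$ contains at most $2\Xi_0\Lambda^{\delta'}N_s(\bd A)$ intervals of length $s^d$. Likewise, $\#\mathcal J\le\Xi_0\Lambda^{\delta'}N_\ep(\bd A)$. There are $O(\log\Lambda)$ possible lengths, and $|I|\ep^{-d}\le\Lambda^2$. Hence \eqref{eq:whit} is at most $C\Xi_0^2\Lambda^{5\delta'}\cE_\ep(A)$.

For (ii), consider an $\ep$-ball that meets $A$ at a point of a cell $\eta(I)$ with $|I|=u/2$. The $2\ep$-neighborhood of this ball lies in $\cB_{4\ep}(\eta(I))$, which is covered by $Y_I\le\Xi_0\Lambda^{\delta'}$ balls of radius $\ep$.

Take $\Xi=C\Xi_0^2\Theta^{5\delta'}$. If $\delta'$ is small enough, then $5d\delta'\le\delta$, and $\Xi\in L^p$ by Lemma~\ref{lem:geom}.
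\end{proof}

\begin{prop}\label{prop:cone}
Almost surely, \eqref{eq:as} holds for the field $h^\gamma$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:cell}, almost surely, for all dyadic $I$ and all $\ell\in\N\cup\{\infty\}$, both $\ep^dN_{\ep,\ell}(\eta(I))$ and $\ep^dN^\circ_{\ep,\ell}(\eta(I))$ tend to $c_\ell|I|$. We work on this event.

Let $K$ be compact. Let $K_j$ be the union of the finitely many cells $\eta(I)$ that meet $K$, where $I$ is dyadic of length $2^{-j}$. By continuity of $\eta$, the sets $K_j$ decrease to $K$. Subadditivity gives $\limsup\ep^dN_\ep(K)\le\mathsf c\,\mu(K_j)$. In the other direction, for finite $\ell$ and with the sum over the same cells,
\[
\sum_IN^\circ_{\ep,\ell}(\eta(I))\le N_{\ep,\ell}(K_j)\le N_\ep(K)+\ell\,\ep^{-d}\mu(K_j\setminus K).
\]
So $\liminf\ep^dN_\ep(K)\ge c_\ell\,\mu(K_j)-\ell\,\mu(K_j\setminus K)$. Letting $j\to\infty$ and then $\ell\to\infty$ proves \eqref{eq:as} for $K$. For a general bounded set, use $N_{(1+\theta)\ep}(\overline A)\le N_\ep(A)\le N_\ep(\overline A)$ and let $\theta\to0$.
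\end{proof}

\subsection{Generalization to other GFF variants}

Choose $f\in C_c^\infty(\ud)$ equal to $\gamma\log|\cdot|$ on $U_*:=B_{1/5}(1/4)$. Weight the law of $(h^\gamma,\eta)$ by the Cameron--Martin density for the shift by $f$, and call the result $\widetilde\Prob$. Under $\widetilde\Prob$, the restriction $h^\gamma|_{U_*}$ has the law of $h|_{U_*}$. The density is lognormal, so Propositions~\ref{prop:unif} and~\ref{prop:cone} remain true under $\widetilde\Prob$.

\begin{cor}\label{cor:gff}
Let $h$ be a whole-plane GFF. Almost surely \eqref{eq:as} holds. Almost surely, for all $\delta,R>0$, conclusions (i) and (ii) of Proposition~\ref{prop:unif} hold with a finite $\Xi$ for all $A\subset B_R(0)$ and all $\ep$ below a positive threshold independent of $A$.
\end{cor}

\begin{proof}
Consider sets $A\subset B_{1/8}(1/4)$. Below a random threshold, the counts of $A$, $\bd A$ and $\cB_{2\ep}(A)$ depend only on the field in $U_*$. Above the threshold, $N_s(\bd A)$ is bounded uniformly in $A$, and it is at least $1$ for nonempty $A$. So changing the field outside $U_*$ changes $\cE_\ep(A)$ by a bounded factor. The assertions for these sets thus follow from those for $h^\gamma$ under $\widetilde\Prob$. They are also unaffected by adding a constant to the field. Since $h$ is translation and scale invariant modulo additive constants, they hold in every ball.
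\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:as} and~\ref{thm:rate}]
Theorem~\ref{thm:rate} follows from Corollary~\ref{cor:gff}, after enlarging $C$ to cover the values of $\ep$ above the threshold.

For Theorem~\ref{thm:as} it remains to add a continuous function $f$ to the GFF $h$. We use the localization in \cite[Section 5.2]{GS}. If $a\le f\le a'$ on a neighborhood of a compact set $K'$, then Weyl scaling gives, for small $\ep$,
\[
N_{\ep e^{-\xi a}}(K';D_h)\le N_\ep(K';D_{h+f})\le N_{\ep e^{-\xi a'}}(K';D_h).
\]
All limit points of $\ep^dN_\ep(K';D_{h+f})$ therefore lie between $\mathsf c\,e^{\gamma a}\mu_h(K')$ and $\mathsf c\,e^{\gamma a'}\mu_h(K')$.

Now let $K$ be compact. Almost surely, $\mu_h$ gives no mass to the dyadic grid lines. For the upper bound, apply the above to the intersections of $K$ with the closed squares of a fine dyadic grid, and add. For the lower bound, use slightly shrunken squares, so that no small ball meets two of them. Let the shrinking and then the mesh tend to zero. By uniform continuity of $f$, we get $\ep^dN_\ep(K;D_{h+f})\to\mathsf c\int_Ke^{\gamma f}d\mu_h$. Bounded sets are treated as in Proposition~\ref{prop:cone}.
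\end{proof}

\section{Gaussian fluctuations}\label{sec:clt}

From now on, $h$ is the normalized whole-plane GFF and $t=\ep^{-d}$. For a bounded open set $U$, put
\[
F_t(U):=N^\circ_\ep(U)-\mathsf c\,t\,\mu(U),\qquad F_t=F_t(h):=F_t(\sq).
\]
The variable $F_t(U)$ is determined by $h|_U$. For a square $S$ we have $F_t(S)=F_{tM_S}(h^S)$.

Let $y_0=(2/\gamma^2-1/4)^{1/2}>0$. Since $\log2/\log3$ is irrational, we can fix $n\in\{2,3\}$ such that
\begin{equation}\label{eq:n}
y_0\log n\notin\pi\Z .
\end{equation}
Let $\cD_0$ consist of the integer translates of $\sq$. Obtain the family of open squares $\cD_{k+1}$ by dividing each square of $\cD_k$ into $n^2$ equal squares. Let $\cD_k(\sq)$ be the set of squares of $\cD_k$ inside $\sq$. The grid lines almost surely have no mass, so
\[
\Delta_t:=F_t-\sum_{S\in\cD_1(\sq)}F_t(S)
\]
satisfies $0\le\Delta_t\le N_\ep(\cB_{2\ep}(\Gamma_1))$, where $\Gamma_1=\bigcup_{S\in\cD_1(\sq)}\bd S$.

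\subsection{Moments for a square}

Fix finitely many squares of $\cD_0$. For a compact subset $\Gamma$ of the union of their closures, let
\[
Z_\lambda(\Gamma):=\sum_{\overline S\cap\Gamma\ne\varnothing}W_S^{\lambda d},
\]
where $S$ ranges over these squares and their descendants of all generations. When $Z_\lambda(\Gamma)<\infty$, the closures of the maximal such squares with $W_S<s$ cover $\Gamma$. Each of them either belongs to $\cD_0$ or has a parent $S'$ with $W_{S'}\ge s$. Thus
\begin{equation}\label{eq:Z}
N_s(\Gamma)\le C\big(1+s^{-\lambda d}Z_\lambda(\Gamma)\big),\qquad s>0.
\end{equation}

\begin{lem}\label{lem:Z}
Let $0<\lambda\le1/2$.
\begin{enumerate}[(i)]
\item If $\zeta(\lambda)>\alpha$ and $\Gamma$ meets at most $Kn^{j\alpha}$ closed squares of $\cD_j$ for every $j$, then $\E Z_\lambda(\Gamma)\le CK$.
\item If $\zeta(\lambda)>1$, then $Z_\lambda(\Gamma_1)\in L^p$ for some $p>2$.
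\end{enumerate}
\end{lem}

\begin{proof}
Let $S,S'$ have side $r$ and centers $z,z'$. We have $W_S^d=M_SW_\sq(h^S)^d$. Weighting the law of $h$ by $M_S^s$, or by $M_S^\lambda M_{S'}^\lambda$, shifts $h$ by a continuous function. The oscillation of this function on $B_r(z)$ and on $B_r(z')$ is bounded uniformly. Weyl scaling, the moment bound for $W_\sq$, and the Cauchy--Schwarz inequality give, for $0<s<4/\gamma^2$,
\[
\E W_S^{sd}\le Cr^{\zeta(s)},\qquad
\E\big[W_S^{\lambda d}W_{S'}^{\lambda d}\big]\le C\,\E[M_S^\lambda M_{S'}^\lambda]\le Cr^{2\zeta(\lambda)}(r\vee|z-z'|)^{-\gamma^2\lambda^2}.
\]
The first bound proves (i). For (ii), let $Z^{(j)}$ be the contribution of the squares of side $r=n^{-j}$. Since $\gamma\lambda<1$, the second bound gives $\|Z^{(j)}\|_2\le Cr^{\zeta(\lambda)-1}$. For a fixed $p_0\in(2,8/\gamma^2)$, the first bound gives $\|Z^{(j)}\|_{p_0}\le Cr^{-1}$. By interpolation, $\sum_j\|Z^{(j)}\|_p<\infty$ if $p>2$ is close enough to $2$.
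\end{proof}

\begin{prop}\label{prop:mom}
There are $p\in(2,3\wedge 8/\gamma^2)$ and $\lambda\in(0,1/2)$ such that, for every $\delta>0$ and all $t>0$,
\[
\|F_t\|_p\le C\langle t\rangle^\delta(1+t^{1/2}),\qquad\|\Delta_t\|_p\le C\langle t\rangle^\delta(1+t^\lambda).
\]
\end{prop}

\begin{proof}
Choose $\lambda<1/2$ with $\zeta(\lambda)>1$. We work under $\widetilde\Prob$ with the square $S_*=\frac14+\frac18\sq$. Let $g=(h^\gamma)^{S_*}$, and let $M=M_{S_*}$ be computed from $h^\gamma$. Then $g|_\ud$ has the law of $h|_\ud$, and $M$ is lognormal. Apply Proposition~\ref{prop:unif} at radius $\ep M^{1/d}$ to $S_*$ and to the image of $\Gamma_1$ in $\overline{S_*}$. Using \eqref{eq:Z}, we obtain
\begin{align*}
|F_t(g)|&\le C\,\Xi\langle M\rangle^\delta\langle t\rangle^\delta\Big(1+t^{1/2}\big(\mu_g(\overline\sq)^{1/2}+Z_{1/2}(\Gamma_1)\big)\Big),\\
\Delta_t(g)&\le C\,\Xi\langle M\rangle^\delta\langle t\rangle^\delta\big(1+t^\lambda Z_\lambda(\Gamma_1)\big).
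\end{align*}
Here the variables $Z$ are formed from $g$ and the descendants of $\sq$, so they depend only on $g|_\ud$. They and $\mu_g(\overline\sq)^{1/2}$ have a finite moment of some order greater than $2$ that does not depend on $\delta$. We may take $\Xi$ to have a finite moment of any given order. H\"older's inequality completes the proof.
\end{proof}

We keep this $p$ for the rest of the paper. We write $b$ for a large positive exponent and $\beta$ for a small one. They may change from line to line, but they depend only on $\gamma$, and never on $\delta$.

Write $\phi(t)\preceq t^a$ if $|\phi(t)|\le C(t^a+t^{-1})$ for all $t>0$. By Proposition~\ref{prop:mom}, every norm and moment to which we apply this notation is $O(1/t)$ for $t\le1$. So only $t\ge1$ needs checking. If $\phi(t)\preceq t^a$ with $0\le a\le3$, and $S$ has side $r$ and lies in a fixed bounded region, then
\begin{equation}\label{eq:sub}
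\E|\phi(tM_S)|\le Cr^{\zeta(a)}t^a+Cr^{-b},\qquad t\ge1.
\end{equation}

\subsection{Conditional mean and variance}

Let $\cO=\cO_\sq$. The first lemma says that conditioning on $\cO$ has little effect on small squares.

\begin{lem}\label{lem:mix}
Let $H_t$ be a jointly measurable function of $t$ and $h|_\sq$, and put $H_t(S)=H_{tM_S}(h^S)$. Suppose that $\|H_t\|_q\preceq t^a$ and $\E H_t\preceq t^{a'}$, where $q\in(1,2]$ and $a,a'\in[0,2]$. Put $\theta=2-2/q$. Then for $t,k\ge1$ and $r=n^{-k}$,
\[
\sum_{S\in\cD_k(\sq)}\big\|\E[H_t(S)\mid\cO]\big\|_1\le Ck\,r^{\theta+\zeta(a)-2}\,t^a+Cr^{-b}t^{a'}.
\]
\end{lem}

\begin{proof}
Let $S$ have center $z$, and let $\rho=r\vee\operatorname{dist}(z,\bd\sq)$. We claim that
\begin{equation}\label{eq:mix}
\big\|\E[H_t(S)\mid\cO]\big\|_1\le\E\Big[\Big(|\E H_u|+2(r/\rho)^\theta\|H_u\|_q\Big)\Big|_{u=tM_S}\Big].
\end{equation}
If $\rho=r$, this follows from \eqref{eq:exact}. Otherwise $B_\rho(z)\subset\sq$. The harmonic part of $h$ in $B_\rho(z)$ has covariance
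\[
\log(1/\rho)-\log\big|1-(x-z)\overline{(y-z)}/\rho^2\big|.
\]
For a real test function $\varphi$ supported in $B_r(z)$, the conditional mean of $(h-h_r(z),\varphi)$ given $\cO_{B_\rho(z)}$ therefore has variance
\[
\sum_{j\ge1}\frac1{j\rho^{2j}}\Big|\int(x-z)^j\varphi(x)\,d^2x\Big|^2 .
\]
With $r$ in place of $\rho$, this sum is at most $\Var(h-h_r(z),\varphi)$. So the sum itself is at most $(r/\rho)^2\Var(h-h_r(z),\varphi)$.

The increment $h_r(z)-h_\rho(z)$ is independent of $\cO_{B_\rho(z)}$, and is also independent of $h^S|_\ud$. Let $\mathcal G=\cO_{B_\rho(z)}\vee\sigma(h_r(z))$. It follows that the Gaussian spaces generating $h^S|_\ud$ and $\mathcal G$ have correlation at most $r/\rho$. By \eqref{eq:exact}, this remains true conditionally on $h_r(z)$.

For Gaussian spaces, the maximal correlation of square-integrable functionals equals that of linear functionals (the theorem of Gebelein and Kolmogorov--Rozanov; see \cite[Chapter 10]{Jan}). Thus, given $h_r(z)$, the operator $\Phi\mapsto\E[\Phi\mid\mathcal G]-\E\Phi$ on functions of $h^S|_\ud$ has norm at most $r/\rho$ on $L^2$. Its norm on $L^1$ is at most $2$. By Riesz--Thorin interpolation, its norm on $L^q$ is at most $2(r/\rho)^\theta$. Since $\cO\subset\mathcal G$, this proves \eqref{eq:mix}.

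Now apply \eqref{eq:sub} and sum over $S$, using
\[
\sum_S(r/\rho)^\theta\le Cr^{-1}\sum_{j\le1/r}j^{-\theta}\le Ckr^{\theta-2}.\qedhere
\]
\end{proof}

Define $\mathcal P\phi(t):=n^2\,\E\phi(tM)$, where $M$ has the law of $M_S$ for $S\in\cD_1(\sq)$.

\begin{lem}\label{lem:renewal}
Let $a\in\{1/2,1\}$ and let $\phi$ be measurable. Suppose that $\phi(t)\preceq t^{a+\delta}$ for every $\delta>0$, and that $(\phi-\mathcal P\phi)(t)=O(t^{a-\beta})$ for $t\ge1$. Then there are $K\in\R$ and $\beta'>0$ such that $\phi(t)=Kt^a+O(t^{a-\beta'})$ for $t\ge1$. If $a=1/2$, then $K=0$.
\end{lem}

\begin{proof}
Write $\widehat f(s)=\int f(x)e^{-sx}dx$. Under the substitution $\phi\mapsto e^{-ax}\phi(e^x)$, the operator $\mathcal P$ becomes convolution with a Gaussian function $g$ satisfying $\widehat g(s)=n^{2-\zeta(a+s)}$. Let $\psi(x)=e^{-ax}\phi(e^x)\mathbf 1_{x\ge0}$ and $\omega=\psi-g*\psi$. The cutoff at $x=0$ contributes only terms with Gaussian decay, so $|\omega(x)|\le Ce^{-\beta|x|}$. For $0<\operatorname{Re}s<\beta$ we get
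\begin{equation}\label{eq:mellin}
\widehat{g*\psi}(s)=\frac{\widehat g(s)\,\widehat\omega(s)}{1-\widehat g(s)} .
\end{equation}
The right side is meromorphic in $|\operatorname{Re}s|<\beta$. In any smaller strip it has finitely many poles and Gaussian decay in $\operatorname{Im}s$.

If $a=1$, then $|\widehat g(iy)|<1$ for real $y\ne0$, and $1-\widehat g$ has a simple zero at $0$ because $\zeta'(1)\ne0$. If $a=1/2$, then
\[
\zeta(\tfrac12+iy)=1+\gamma^2/8+\gamma^2y^2/2+2iy.
\]
So $\widehat g(iy)=1$ would require $y=\pm y_0$ and $y_0\log n\in\pi\Z$, which \eqref{eq:n} excludes.

Hence, for some $\beta'\in(0,\beta)$, the function in \eqref{eq:mellin} has no pole in $|\operatorname{Re}s|\le\beta'$, except possibly a simple pole at $0$ when $a=1$. Invert the transform on the line $\operatorname{Re}s=\beta'$ and move the contour to $\operatorname{Re}s=-\beta'$. This gives $g*\psi(x)=K+O(e^{-\beta'x})$, where $K$ is the residue at $0$. Finally, $\psi=\omega+g*\psi$.
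\end{proof}

\begin{prop}\label{prop:cond}
There are $\sigma\ge0$, $\beta>0$ and $q>1$ such that, with $G_t:=F_t^2-\sigma^2t\,\mu(\sq)$,
\[
\big\|\E[F_t\mid\cO]\big\|_2\preceq t^{1/2-\beta},\qquad\big\|\E[G_t\mid\cO]\big\|_q\preceq t^{1-\beta}.
\]
In particular, $\E F_t^2=\sigma^2t+O(t^{1-\beta})$ for $t\ge1$.
\end{prop}

\begin{proof}
Let $t,k\ge1$ and $r=n^{-k}$. Sums over $S$ run over $\cD_k(\sq)$. Iterating the definition of $\Delta_t$, and using Proposition~\ref{prop:mom} and \eqref{eq:exact}, gives
\begin{equation}\label{eq:split}
\Big\|F_t-\sum_SF_t(S)\Big\|_2\le Cr^{-b}t^{1/2-\beta}.
\end{equation}

\emph{Step 1: the mean.} The function $\phi(t)=\E F_t$ satisfies $\phi-\mathcal P\phi=\E\Delta_t$, by \eqref{eq:exact}. Proposition~\ref{prop:mom} and Lemma~\ref{lem:renewal} with $a=1/2$ give $\E F_t\preceq t^{1/2-\beta}$.

\emph{Step 2: the conditional mean.} Apply Lemma~\ref{lem:mix} with $H_t=F_t$, $q=2$ and $a=1/2+\delta$. For small $\delta$ we have $\zeta(a)\ge1+\gamma^2/8$. Together with \eqref{eq:split}, this gives
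\[
\big\|\E[F_t\mid\cO]\big\|_1\le Ck\,r^{\gamma^2/8}t^{1/2+\delta}+Cr^{-b}t^{1/2-\beta}.
\]
Choose $k$ so that $r\asymp t^{-\beta/(2b)}$, and then choose $\delta$ small. The right side becomes $O(t^{1/2-\beta})$ with a new $\beta$. The $L^p$ norm of $\E[F_t\mid\cO]$ is $O(t^{1/2+\delta})$ for every $\delta$, and $p>2$ is fixed. Interpolation gives the first assertion.

\emph{Step 3: cross terms.} The variable $\E[F_u\mid\cO]$ is a function $\Psi(u,h|_\ud)$, since it depends only on $u$ and the harmonic part of $h$ in $\sq$. The variable $M_S$ is $\cO_S$-measurable. So the Markov property gives
\begin{equation}\label{eq:Psi}
\E[F_t(S)\mid\cO_S]=\Psi(tM_S,h^S|_\ud).
\end{equation}
By Step 2 and \eqref{eq:exact}, this has $L^2$ norm at most $Cr^{-b}t^{1/2-\beta}$. If $S'\ne S$, then $F_t(S')$ is $\cO_S$-measurable. Also $\cO\subset\cO_S$. Hence
\[
\big\|\E[F_t(S)F_t(S')\mid\cO]\big\|_1\le\big\|\E[F_t(S)\mid\cO_S]\big\|_2\,\|F_t(S')\|_2\le Cr^{-b}t^{1-\beta}.
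\]
Combining this with \eqref{eq:split} and Proposition~\ref{prop:mom}, we get
\begin{equation}\label{eq:squares}
\Big\|\E\Big[F_t^2-\sum_SF_t(S)^2\,\Big|\,\cO\Big]\Big\|_1\le Cr^{-b}t^{1-\beta}.
\end{equation}

\emph{Step 4: the variance.} By \eqref{eq:squares} with $k=1$, the function $\phi(t)=\E F_t^2$ satisfies the hypotheses of Lemma~\ref{lem:renewal} with $a=1$. So $\E F_t^2=\sigma^2t+O(t^{1-\beta})$ for some $\sigma\ge0$. Since $\E\mu(\sq)=1$, this says that $\E G_t\preceq t^{1-\beta}$.

\emph{Step 5: the conditional variance.} We have $\|G_t\|_{p/2}\preceq t^{1+\delta}$, because $p/2<4/\gamma^2$. Also $G_t(S)=F_t(S)^2-\sigma^2t\,\mu(S)$, and $\zeta(1+\delta)\ge2$ for small $\delta$. Lemma~\ref{lem:mix} with $q=p/2$, together with \eqref{eq:squares}, gives
\[
\big\|\E[G_t\mid\cO]\big\|_1\le Ck\,r^{2-4/p}t^{1+\delta}+Cr^{-b}t^{1-\beta}.
\]
Choose $k$ and $\delta$ as in Step 2. Interpolating between $L^1$ and $L^{p/2}$ gives the second assertion for any $q\in(1,p/2)$.
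\end{proof}

\subsection{Positivity of the variance}

We show that resampling the field in a disk can increase its area a great deal without much effect on its covering number. Let $B=B_{1/4}(0)$ and $B'=B_{1/3}(0)$. Fix $u_0$ so large that the $\cO_B$-measurable event
\[
E:=\{D(\bd B,\bd B')\ge2u_0^{-1/d}\}
\]
has positive probability. Put
\[
\ep_0=(2u_0)^{-1/d},\qquad\mathsf A=\mathsf c\,u_0\,\mu(B),\qquad\mathsf N=N_{\ep_0}(\overline{B'};D^\sq).
\]

\begin{lem}\label{lem:support}
Almost surely, the conditional law of $\mathsf A-\mathsf N$ given $\cO_B$ has support unbounded above.
\end{lem}

\begin{proof}
We construct a deterministic countable family of functions $f\in C_c^\infty(B)$ such that, almost surely, $\sup_f(\mathsf A-\mathsf N)(h+f)=\infty$. This suffices, since by the Cameron--Martin theorem $h$ and $h+f$ have equivalent conditional laws given $\cO_B$.

For $i\ge2$ let $\rho_i=4^{-i}$, and let $V_{i,j}=B_{j\rho_i/40}(\rho_i)$ for $1\le j\le4$. Choose a smooth function $\chi_i$ with values in $[0,1]$, equal to $1$ on $V_{i,1}$ and supported in $V_{i,2}$. Our family consists of the finite sums $\sum a_i\chi_i$ with integers $a_i\ge0$. Put
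\[
K_i=\{\rho_i/2\le|z|\le2\rho_i\}\setminus V_{i,3},\qquad U_i=\{\rho_i/3<|z|<3\rho_i\}\setminus\overline{V_{i,2}},
\]
and let $w_i=\diam(\overline{V_{i,3}};D^{V_{i,4}})$. Every $f$ in the family vanishes on every $U_i$. By scaling, a small positive moment of $\diam(K_i;D^{U_i})+w_i$ decays geometrically in $i$. So almost surely there is $i_0$ such that
\[
\sum_{i\ge i_0}\big(\diam(K_i;D^{U_i})+w_i\big)\le\ep_0/4 .
\]
The ratio $w_i^d/\mu(V_{i,1})$ is finite and its law does not depend on $i$. By Fatou's lemma, almost surely there is $K<\infty$ such that the ratio is at most $K$ for infinitely many $i\ge i_0$.

For each such $i$, let $a_i\ge0$ be the largest integer with $e^{\xi a_i}w_i\le\ep_0/4$. Let $f$ be the sum of $a_i\chi_i$ over any finite set of these indices. Each index used satisfies
\[
\mu_{h+f}(V_{i,1})=e^{\gamma a_i}\mu_h(V_{i,1})\ge e^{-\gamma}(\ep_0/4)^d/K .
\]
So $\mathsf A(h+f)$ can be made arbitrarily large.

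On the other hand, for $D^\sq_{h+f}$ the set $\bigcup_{i\ge i_0}K_i$ has diameter at most $\ep_0/4$. Every point of $V_{i,3}$, $i\ge i_0$, is within distance $\ep_0/4$ of this set. One $\ep_0$-ball therefore covers $B_{2\rho_{i_0}}(0)$. The rest of $\overline{B'}$ is a compact subset of $\sq\setminus\overline{B_{3\rho_{i_0}/2}(0)}$, where $f$ vanishes. Its covering number is thus bounded independently of $f$, and so is $\mathsf N(h+f)$.
\end{proof}

\begin{prop}\label{prop:pos}
We have $\sigma>0$.
\end{prop}

\begin{proof}
We use a projection bound for the variance, in the spirit of \cite{WA}. Let $r=n^{-k}$ and $t=u_0r^{-(2-\gamma^2/2)}$. Choose at least $r^{-2}/9$ squares $S\in\cD_k(\sq)$ whose centers are at mutual distance at least $3r$. Let $B_S$ be the disk of radius $r/4$ concentric with $S$, and let $\mathcal G=\cO_{\bigcup B_S}$. The fields $h|_{B_S}$ are conditionally independent given $\mathcal G$. By Bessel's inequality,
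\begin{equation}\label{eq:bessel}
\E F_t^2\ge\sum_S\E\Var\big(\E[F_t\mid\mathcal G,h|_{B_S}]\,\big|\,\mathcal G\big).
\end{equation}
In the term indexed by $S$, we may replace $F_t$ by $F_t-F_t(\sq\setminus\overline{B_S})$, since the subtracted variable is conditionally independent of $h|_{B_S}$. Note that
\[
0\le N^\circ_\ep(\sq)-N^\circ_\ep(\sq\setminus\overline{B_S})\le N_\ep(\cB_{2\ep}(\overline{B_S})).
\]
On the $\mathcal G$-measurable event $E_S=\{tM_S\in[u_0,2u_0],\ h^S\in E\}$, scaling therefore gives
\[
-2\mathsf A(h^S)\le F_t-F_t(\sq\setminus\overline{B_S})\le\mathsf N(h^S)-\mathsf A(h^S).
\]
Both bounds are determined by $\mathcal G$ and $h|_{B_S}$, so they also hold for the inner conditional expectation in \eqref{eq:bessel}.

Let $\mathsf A'$ be the value of $\mathsf A$ after the field in $B$ is resampled given $\cO_B$. Lemma~\ref{lem:support} shows that
\[
\pi_0:=\Prob\big(E\cap\{\mathsf A-\mathsf N\ge2\mathsf A'+1\}\big)>0 .
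\]
A variance is half the mean square difference of two independent copies. By \eqref{eq:exact}, each term of \eqref{eq:bessel} is thus at least $\frac12\pi_0\,\Prob\{tM_S\in[u_0,2u_0]\}$.

Since $\gamma Q=2+\gamma^2/2$, the event $\{tM_S\in[u_0,2u_0]\}$ says that $h_r(z)-\gamma\log(1/r)\in[0,\gamma^{-1}\log2]$, where $z$ is the center of $S$. Its probability is comparable to $r^{\gamma^2/2}/\sqrt{\log(1/r)}$. Summing over $S$ gives $\E F_t^2\ge C^{-1}t/\sqrt{\log t}$ along a sequence $t\to\infty$. If $\sigma$ were zero, this would contradict Proposition~\ref{prop:cond}.
\end{proof}

\subsection{Proof of the central limit theorem}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Choose $\alpha\in(1,1+\gamma^2/8)$ larger than the dimensions of the boundaries $\bd A_i$. Choose $\lambda<1/2$ with $\zeta(\lambda)>\alpha$. Let $a>0$ be small, and let $k=k(t)$ satisfy $r=n^{-k}\asymp t^{-a}$. Let $\mathcal A_i$ be the set of $S\in\cD_k$ with $\overline S\subset\inte A_i\setminus\bd\ud$, and put $\mathcal A=\bigcup_i\mathcal A_i$.

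\emph{Step 1: reduction to squares.} Fix $i$. Let $A'=A_i\setminus\bigcup_{S\in\mathcal A_i}\overline S$ and $\Gamma'=\bigcup_{S\in\mathcal A_i}\bd S$. By \eqref{eq:super} and subadditivity,
\begin{equation}\label{eq:sandwich}
N^\circ_\ep(A')\le N_\ep(A_i)-\sum_{S\in\mathcal A_i}N^\circ_\ep(S)\le N_\ep(A')+N_\ep(\cB_{2\ep}(\Gamma')).
\end{equation}
Lemma~\ref{lem:Z}(i) and \eqref{eq:Z} give $\E N_\ep(\Gamma')\le Cr^{-2}t^\lambda$.

The set $A'$ is covered by the $O(r^{-\alpha})$ closed squares of $\cD_k$ that meet $\bd A_i\cup\bd\ud$. So $\E\mu(\overline{A'})\le Cr^{2-\alpha}$. The set $\bd A'$ lies in the union of $\bd A_i$ and the boundaries of these squares. It therefore meets at most $Cn^{j\alpha}$ closed squares of $\cD_j$, for every $j$ and uniformly in $k$. Hence $\E Z_\lambda(\bd A')\le C$. When $t\ge1$ and $\mu(\overline{A'})\le1$, the bound \eqref{eq:Z} gives
\[
\cE_\ep(A')\le Ct^{1/2}\big(1+Z_\lambda(\bd A')\big)\big(t^{-1}\vee\mu(\overline{A'})\big)^{1/2-\lambda}.
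\]
So, if $a$ is small, $N_\ep(\Gamma')$ and $\cE_\ep(A')$ are both smaller than $\sqrt t$ by a positive power of $t$, with probability tending to one. Apply Corollary~\ref{cor:gff} to \eqref{eq:sandwich} with $\delta$ small. We obtain
\begin{equation}\label{eq:reduce}
t^{-1/2}\Big(N_\ep(A_i)-\mathsf c\,t\,\mu(A_i)-\sum_{S\in\mathcal A_i}F_t(S)\Big)\longrightarrow0\quad\text{in probability.}
\end{equation}

\emph{Step 2: moments of the summands.} The squares $S=z+r\sq$ in $\mathcal A$ need not lie in $\sq$, so we need a substitute for \eqref{eq:exact}. For $x\in\ud$, the covariance of $h_r(z)$ and $h^S(x)$ equals $\log_+|z+rx|$ minus the average of this function over $\bd\ud$. This is an $r$-Lipschitz function with mean zero on $\bd\ud$, so it extends to a Cameron--Martin function of norm $O(r)$. The projection of $h_r(z)$ onto the Gaussian space of $h^S|_\ud$ thus has norm $O(r)$, while $\Var h_r(z)\to\infty$.

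It follows that the density of $(M_S,h^S|_\ud)$ with respect to the product of its marginals is the corresponding density for a bivariate normal vector whose correlation tends to zero. It is therefore bounded in any given $L^s$, $s<\infty$, once $r$ is small. By H\"older's inequality, for each fixed $q>1$, all small $r$ and all $\Phi\ge0$,
\begin{equation}\label{eq:RN}
\E\Phi(M_S,h^S|_\ud)\le C\big(\E\Phi(\widehat M,h|_\ud)^q\big)^{1/q},
\end{equation}
where $\widehat M$ is a copy of $M_S$ independent of $h$.

Let $\mathcal F_t=\cO_{\bigcup_{S\in\mathcal A}S}$. Given $\mathcal F_t$, the fields $h|_S$, $S\in\mathcal A$, are independent, and each has the same conditional law as it has given $\cO_S$. The identity \eqref{eq:Psi} holds for these squares, as does its analog for $G_t$. Proposition~\ref{prop:cond}, \eqref{eq:RN} and \eqref{eq:sub} give
\begin{equation}\label{eq:m12}
\begin{aligned}
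\sum_{S\in\mathcal A}\big\|\E[F_t(S)\mid\mathcal F_t]\big\|_1&\le Cr^{-b}t^{1/2-\beta},\\
\sum_{S\in\mathcal A}\big\|\E[F_t(S)^2-\sigma^2t\,\mu(S)\mid\mathcal F_t]\big\|_1&\le Cr^{-b}t^{1-\beta}.
\end{aligned}
\end{equation}
If $a$ is small, these are $o(\sqrt t)$ and $o(t)$ respectively.

Next, fix $p'\in(2,p)$, so that $\zeta(p'/2)>2$. Choose $q>1$ with $p'q\le p$ and $\zeta(p'q/2)>2q$. By Proposition~\ref{prop:mom}, \eqref{eq:RN} and \eqref{eq:sub},
\begin{equation}\label{eq:lyap}
\sum_{S\in\mathcal A}\E|F_t(S)|^{p'}\le Cr^{-2}\Big(r^{\zeta(p'q/2+\delta)}t^{p'q/2+\delta}+r^{-b}\Big)^{1/q}=o(t^{p'/2}),
\end{equation}
provided that $a$ is small and $\delta$ is small compared with $a$.

\emph{Step 3: convergence.} Fix $v_1,\dots,v_m\in\R$. Put
\[
v=\sum_iv_i\mathbf 1_{A_i},\qquad v_S=\sum_iv_i\mathbf 1_{\{S\in\mathcal A_i\}},\qquad\Sigma_t=t^{-1/2}\sum_{S\in\mathcal A}v_SF_t(S).
\]
For every integrable function $V$ of $h$, we have $\E[V\mid\mathcal F_t]\to V$ in $L^1$. Indeed, for a test function $\varphi$, the Poincar\'e inequality on the squares shows that $(h,\varphi)-\E[(h,\varphi)\mid\mathcal F_t]$ has variance $O(r^2)$. Bounded Lipschitz functions of finitely many such pairings are dense in $L^1$.

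By the area bound in Step 1, $\sum_Sv_S^2\,\mu(S)\to\int v^2d\mu$ in $L^1$. So \eqref{eq:m12} shows that, in probability,
\[
\E[\Sigma_t\mid\mathcal F_t]\to0,\qquad\Var(\Sigma_t\mid\mathcal F_t)\to\sigma^2\int v^2\,d\mu .
\]
The bound \eqref{eq:lyap} verifies Lyapunov's condition for the conditionally independent summands, in probability. Applying Lyapunov's theorem along almost surely convergent subsequences gives
\[
\E[e^{i\Sigma_t}\mid\mathcal F_t]\longrightarrow\exp\Big(-\frac{\sigma^2}2\int v^2\,d\mu\Big)\quad\text{in probability.}
\]
For every bounded function $V$ of $h$, it follows that
\[
\E[Ve^{i\Sigma_t}]\longrightarrow\E\Big[V\exp\Big(-\frac{\sigma^2}2\int v^2\,d\mu\Big)\Big]=\E\Big[V\exp\Big(i\sigma\sum_{j\le m}v_j\mathcal W(A_j)\Big)\Big].
\]
Together with \eqref{eq:reduce} and Proposition~\ref{prop:pos}, this proves the theorem.
\end{proof}

\end{document}
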